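\documentclass[11pt]{article}
\usepackage{amsmath, amsthm, amssymb}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\Sp{\mathbb S}
\def\ee{\varepsilon}
\def\pf{\noindent{\bf Proof.} }

\begin{document}

\title{\Large\bf Sharp spectral inequality and null controllability for the restricted fractional Laplacian and killed subordinate Brownian motions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Lebeau--Robbiano spectral inequality for the fractional Laplacian $(-\Delta)^s$ with zero exterior condition in a bounded $C^{1,1}$ domain of $\R^d$. A sum of eigenfunctions with eigenvalues at most $\lambda$ is controlled by its restriction to any set of positive measure, with a constant $\exp(C\lambda^{1/(2s)})$, and the exponent is optimal. The result holds for a class of killed subordinate Brownian motions, with or without a Gaussian component. As a corollary, the fractional heat equation is null controllable in every time from every such set if and only if $s>1/2$. The proof starts from the resurrection formula which links the killed subordinate process to the subordinate killed process.
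\end{abstract}

\bigskip
\noindent{\bf AMS 2020 Mathematics Subject Classification}: 35R11, 93B05, 35P10, 60J35

\bigskip
\noindent{\bf Keywords and phrases}: spectral inequality, null controllability, fractional Laplacian, subordinate Brownian motion, resurrection kernel

\section{Introduction}

A spectral inequality measures how small a sum of eigenfunctions can be on a given set. In analysis it is a quantitative form of unique continuation. In control theory it is the main step in steering a heat equation to rest by a source which acts only on that set.

For the Dirichlet Laplacian in a smooth bounded domain $D$, the theory goes back to Lebeau and Robbiano \cite{LR}, Lebeau and Zuazua \cite{LZ}, and Jerison and Lebeau \cite{JL}. If $\omega\subset D$ is open and non-empty, and $u$ is a sum of eigenfunctions with eigenvalues at most $\lambda$, then $\|u\|_{L^2(D)}\le Ce^{C\sqrt\lambda}\|u\|_{L^2(\omega)}$. Apraiz, Escauriaza, Wang and Zhang \cite{AEWZ} treated measurable sets $\omega$ and less smooth domains. The $s$-th power of the Dirichlet Laplacian has the same eigenfunctions, and its heat equation is null controllable when $s>1/2$; see Micu and Zuazua \cite{MZ} and Miller \cite{M1}.

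Much less is known for the fractional Laplacian with zero exterior condition, also called the restricted or integral fractional Laplacian. On an interval, Biccari and Hern\'andez-Santamar\'ia \cite{BH} proved that its heat equation is null controllable exactly when $s>1/2$. They used the eigenvalue asymptotics of Kwa\'snicki \cite{Kw2} and the moment method, which is one-dimensional. In higher dimensions, Biccari, Warma and Zuazua \cite{BWZ1,BWZ2} used the Pohozaev identity to obtain controls which act near, or on, a sufficiently large part of the boundary. Null controllability from an arbitrary open set was left open; see the survey \cite{BWZ1}. The missing tool is a spectral inequality, and the purpose of this paper is to prove it.

We now describe the setting. Let $X$ be a Brownian motion in $\R^d$ $(d\ge1)$ with generator $\Delta$. Let $S$ be an independent subordinator whose Laplace exponent is a complete Bernstein function (see \cite{SSV}):
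\begin{equation}\label{e:phi}
\phi(\eta)=b\eta+\int_{(0,\infty)}\Big(\frac1t-\frac1{t+\eta}\Big)\,m(dt),\qquad b\ge0,\quad \int_{(0,\infty)}\frac{m(dt)}{t(1+t)}<\infty .
\end{equation}
Put $Y_t:=X_{S_t}$. The following assumption is in force throughout.

\begin{enumerate}
\item[{\bf (A)}] There are $s\in(0,1]$ and $r_0,c_0\ge1$ such that $\phi$ continues holomorphically from $(r_0,\infty)$ to the region $\Sigma:=\{|\zeta|>r_0,\ |\arg\zeta|<7\pi/4\}$ of the Riemann surface of the logarithm, and $c_0^{-1}|\zeta|^s\le|\phi(\zeta)|\le c_0|\zeta|^s$ on $\Sigma$.
\end{enumerate}

Let $D$ be a bounded open set. Functions on $D$ are complex valued and are extended by zero. Let $-A$ be the generator in $L^2(D)$ of $Y$ killed upon leaving $D$. Thus $A$ is the self-adjoint operator of the form
$$\mathcal E(f,f)=\int_{\R^d}\phi(|\xi|^2)|\widehat f(\xi)|^2\,d\xi$$
on the closure of $C_c^\infty(D)$ in $H^s(\R^d)$. Its spectrum is discrete. Denote by $E_\lambda$ the span of the eigenfunctions of $A$ with eigenvalues at most $\lambda$. A domain is a connected open set. Our main result is as follows.

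\begin{thm}\label{T1}
Suppose that $D$ is a bounded $C^{1,1}$ domain and that $\omega\subset D$ is a measurable set of positive measure.

(i) There exists $C=C(\phi,D,\omega)$ such that for all $\lambda>0$ and $u\in E_\lambda$,
\begin{equation}\label{e:main}
\|u\|_{L^2(D)}\le C\exp\big(C\lambda^{1/(2s)}\big)\,\|u\|_{L^1(\omega)} .
\end{equation}

(ii) If $D\setminus\omega$ contains a ball, there exists $c>0$ such that for every large $\lambda$ some non-zero $u\in E_\lambda$ satisfies
$\|u\|_{L^2(D)}\ge\exp(c\lambda^{1/(2s)})\|u\|_{L^2(\omega)}$.
\end{thm}

\begin{exa}\rm
Assumption (A) holds in the following cases.

(1) $\phi(\eta)=\eta^s$, where $A$ is the restricted fractional Laplacian.

(2) $\phi(\eta)=\sum_{j=1}^n a_j\eta^{s_j}$ with $a_j>0$ and $s_j\in(0,1]$, where $s=\max_j s_j$. This includes the mixed operator $-\Delta+(-\Delta)^\alpha$, for which $s=1$.

(3) $\phi(\eta)=(\eta+a^2)^s-a^{2s}$ with $a>0$, where $Y$ is a relativistic stable process.
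\end{exa}

To the best of our knowledge, \eqref{e:main} is new for the restricted fractional Laplacian even when $D$ and $\omega$ are balls. The classical proof lifts $u$ to a solution of an elliptic boundary value problem in one more variable and applies Carleman estimates. That lifting is not available here, because the eigenfunctions of $A$ are not eigenfunctions of the Laplacian. Unique continuation through the Caffarelli--Silvestre extension \cite{CS}, as in \cite{GSU,RS}, requires both $u$ and $Au$ to be small on an open set. In \eqref{e:main} nothing is assumed about $Au$.

Our starting point is an idea of J.-M. Wang \cite{W}. To estimate exit times of a killed subordinate diffusion, Wang compares it with the subordinate killed diffusion by the resurrection formula of Song and Vondra\v cek \cite{SV}, and sums the resulting geometric series. We apply the same comparison to eigenfunctions. The subordinate killed process is generated by a function of the Dirichlet Laplacian, and the resurrection kernel is a mixture of solutions of $\Delta f=tf$ with $t>0$. So $\Delta+\zeta$ can be inverted explicitly on both terms of the formula. A geometric series then gives, for $u\in E_\lambda$, a holomorphic family $W(\zeta)$ with
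$$(\Delta+\zeta)W(\zeta)=u\quad\mbox{in }D .$$
The series in \cite{W} converges because the domain is small, and ours because $|\zeta|$ is large. The family $W$ turns \eqref{e:main} into a question about the Laplacian with no boundary condition, which we answer by complex analysis and spherical harmonics. One step is a decomposition of $u$ into an oscillating part and a mixture of boundary layers. On the half-line, such a decomposition of the eigenfunctions is due to Kwa\'snicki \cite{Kw1}.

For $T>0$, let $\mathcal C(T)\in[0,\infty]$ be the best constant in
$$\|e^{-TA}f\|_{L^2(D)}\le\mathcal C(T)\Big(\int_0^T\|e^{-tA}f\|^2_{L^2(\omega)}\,dt\Big)^{1/2},\qquad f\in L^2(D).$$
By duality \cite{DR}, $\mathcal C(T)$ is finite if and only if the equation $\partial_ty+Ay=1_\omega g$ is null controllable in time $T$. This means that for every $y(0)\in L^2(D)$, some $g\in L^2((0,T)\times\omega)$ gives $y(T)=0$. The control $g$ can then be chosen with norm at most $\mathcal C(T)\|y(0)\|_{L^2(D)}$.

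\begin{cor}\label{C1}
Let $D$ and $\omega$ be as in Theorem \ref{T1}.

(i) If $s>1/2$, there exists $C=C(\phi,D,\omega)$ such that
\begin{equation}\label{e:cost}
\mathcal C(T)\le C\exp\big(CT^{-1/(2s-1)}\big)\quad\mbox{for all }T>0 .
\end{equation}

(ii) Suppose that $D\setminus\omega$ contains a ball. If $s>1/2$, then $\mathcal C(T)\ge\exp(cT^{-1/(2s-1)})$ for some $c>0$ and all small $T$. If $s=1/2$, then $\mathcal C(T)=\infty$ for all small $T$. If $s<1/2$, then $\mathcal C(T)=\infty$ for all $T$.
\end{cor}

In the parabolic problem $Au$ is a time derivative, so it can be observed as well. For the two model operators and open $\omega$, this lets us drop both the smoothness and the connectedness of $D$.

\begin{thm}\label{T2}
Let $\phi(\eta)=\eta^s$ with $s\in(1/2,1)$, or let $\phi(\eta)=\eta+\eta^\alpha$ with $\alpha\in(0,1)$. Then \eqref{e:cost} holds for every bounded open set $D$ and every non-empty open set $\omega\subset D$.
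\end{thm}

We do not decide whether \eqref{e:main} holds in Lipschitz domains, or whether $\mathcal C(T)$ can be finite for $s=1/2$ and large $T$ when $d\ge2$.

Section 2 constructs $W$ from the resurrection formula. Section 3 shows how smallness passes from $\omega$ to compact subsets of $D$, and from there to a thin layer at the boundary. Section 4 contains the proofs of the results stated above.

We write $\|\cdot\|$ for the norm of $L^2(D)$ and $\|\cdot\|_G$ for the norm of $L^2(G)$. We put $\delta(x):={\rm dist}(x,D^c)$ and $D_\rho:=\{\delta>\rho\}$. The positive constants $c$ and $C$ may change from line to line. They may depend on $\phi$, $D$ and $\omega$, but never on $\lambda$ or $u$.

\section{Resurrection and the local resolvent}

In this section $D$ is any bounded open set. Let $H_0=-\Delta$ on $L^2(\R^d)$, and let $H_D$ be $-\Delta$ on $L^2(D)$ with the Dirichlet condition. The subordinate killed Brownian motion has generator $-\phi(H_D)$. For $t>0$ and $f\in L^2(D)$, define
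$$Q_tf:=\big((t+H_0)^{-1}f\big)\big|_D-(t+H_D)^{-1}f .$$
The operator $Q_t$ is real and symmetric, with norm at most $2/t$. If $\psi\in C_c^\infty(D)$, both resolvents map $(t-\Delta)\psi$ to $\psi$. Hence
\begin{equation}\label{e:Q}
Q_t\Delta\psi=tQ_t\psi .
\end{equation}
In particular $\|Q_t\psi\|\le C_\psi(t^{-1}\wedge t^{-2})$. Inserting $H_0$ and $H_D$ into \eqref{e:phi} and subtracting, we get
\begin{equation}\label{e:res}
\big(\phi(H_0)\psi\big)\big|_D=\phi(H_D)\psi-\int Q_t\psi\,m(dt),\qquad\psi\in C_c^\infty(D).
\end{equation}
This is the resurrection formula of \cite{SV}, written for generators. The kernel of $\int Q_t\,m(dt)$ is the resurrection kernel, denoted by $q_D$ in \cite{W}.

For $\zeta\in\mathbb C\setminus(-\infty,0]$ and $\eta\ge0$, put
\begin{equation}\label{e:dd}
\phi_\zeta(\eta):=\frac{\phi(\eta)-\phi(\zeta)}{\eta-\zeta}=b+\int\frac{m(dt)}{(t+\zeta)(t+\eta)} .
\end{equation}
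We define an operator on $L^2(D)$ with one term for each term on the right of \eqref{e:res}:
$$\Gamma(\zeta):=\phi_\zeta(H_D)+\int\frac{Q_t}{t+\zeta}\,m(dt).$$
The integral converges in operator norm.

\begin{lem}\label{L:inv}
For every $f$ in the domain of $A$,
\begin{equation}\label{e:inv}
(\Delta+\zeta)\Gamma(\zeta)f=(\phi(\zeta)-A)f\quad\mbox{as distributions in }D .
\end{equation}
\end{lem}

\pf Let $\psi\in C_c^\infty(D)$. By \eqref{e:Q} and \eqref{e:res},
$$\Gamma(\zeta)(\Delta+\zeta)\psi=\big(\phi(\zeta)-\phi(H_D)\big)\psi+\int Q_t\psi\,m(dt)=\phi(\zeta)\psi-\big(\phi(H_0)\psi\big)\big|_D .$$
Multiply by $f$ and integrate over $D$. The operator $\Gamma(\zeta)$ is symmetric for the bilinear pairing $\int fg$, and $\int f\,\phi(H_0)\psi=\int(Af)\psi$. This gives \eqref{e:inv}. \qed

\medskip
By \eqref{e:dd} and the definition of $Q_t$, the two parts of $\Gamma(\zeta)$ add up to a Fourier multiplier:
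\begin{equation}\label{e:mult}
\Gamma(\zeta)f=\big(\phi_\zeta(H_0)f\big)\big|_D .
\end{equation}
This gives a second way to check \eqref{e:inv}, and it lets us cross the negative axis. For $\zeta\in\Sigma$, define $\phi_\zeta$ by the quotient in \eqref{e:dd}, and $\Gamma(\zeta)$ by \eqref{e:mult}. In expressions such as $\eta-\zeta$ and $\Delta+\zeta$, a point of $\Sigma$ stands for its projection to $\mathbb C$.

\begin{lem}\label{L:mult}
For $\zeta\in\Sigma$ with $|\zeta|>2r_0$ and for $\eta\ge0$,
$$|\phi_\zeta(\eta)|\le C|\zeta|^{s-1},\qquad|\zeta\phi_\zeta(\eta)-\phi(\zeta)|\le C|\zeta|^{s/2}(1+\eta)^{s/2}.$$
In this region $\Gamma$ is holomorphic and \eqref{e:inv} holds.
\end{lem}

\pf If $|\eta-\zeta|\ge|\zeta|/4$, then $\eta+|\zeta|\le9|\eta-\zeta|$, and so
$$|\phi_\zeta(\eta)|\le C(\eta+|\zeta|)^{s-1}\le C|\zeta|^{s-1}.$$
Otherwise $|\arg\zeta|<\pi/4$, and the disc of radius $|\zeta|/2$ about $\zeta$ lies in the principal sheet of $\Sigma$. Cauchy's estimate gives $|\phi'|\le C|\zeta|^{s-1}$ on the segment from $\zeta$ to $\eta$. This proves the first bound.

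Next, we have the identity
$$\zeta\phi_\zeta(\eta)-\phi(\zeta)=\eta\phi_\zeta(\eta)-\phi(\eta).$$
The left side has modulus at most $C|\zeta|^s$. When $\eta\le|\zeta|$, the right side has modulus at most $C(1+\eta)^s$. So both are bounded by $C(|\zeta|\wedge(1+\eta))^s$ for every $\eta$, which gives the second bound.

For each $\eta$ the function $\zeta\mapsto\phi_\zeta(\eta)$ is holomorphic, and it is locally bounded uniformly in $\eta$. Hence $\Gamma$ is holomorphic, and \eqref{e:inv} extends by analytic continuation. \qed

\medskip
From now on we use the notation
\begin{equation}\label{e:norm}
\mu:=1\vee\lambda^{1/(2s)},\qquad u\in E_\lambda,\qquad\|u\|=1 .
\end{equation}
By (A), $1+\phi(\eta)$ is comparable to $(1+\eta)^s$ for $\eta\ge0$. Therefore
\begin{equation}\label{e:Hs}
\|Af\|\le\mu^{2s}\|f\|\quad\mbox{and}\quad\|f\|_{H^s(\R^d)}\le C\mu^s\|f\|\qquad\mbox{for }f\in E_\lambda .
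\end{equation}
Fix $a_0>2r_0$ with $a_0^s\ge2c_0$, and let
$$\Omega:=\{|\zeta|\ge a_0\mu^2,\ |\arg\zeta|\le3\pi/2\}\subset\Sigma .$$
On $\Omega$ we have $|\phi(\zeta)|\ge2\mu^{2s}$.

\begin{prp}\label{P:W}
The series
$$W(\zeta):=\sum_{k=0}^\infty\phi(\zeta)^{-k-1}\,\Gamma(\zeta)A^ku$$
defines a holomorphic $L^2(D)$-valued function in a neighbourhood of $\Omega$. For $\zeta\in\Omega$,
\begin{equation}\label{e:W}
(\Delta+\zeta)W(\zeta)=u\ \mbox{ in }D,\qquad\|W(\zeta)\|\le\frac C{|\zeta|},\qquad\|\zeta W(\zeta)-u\|\le C\Big(\frac{\mu^2}{|\zeta|}\Big)^{s/2}.
\end{equation}
\end{prp}

\pf By \eqref{e:Hs}, the series $u_\zeta:=\sum_k\phi(\zeta)^{-k-1}A^ku$ converges in $E_\lambda$, locally uniformly near $\Omega$. It satisfies $(\phi(\zeta)-A)u_\zeta=u$ and $\|u_\zeta\|\le C|\zeta|^{-s}$. Since $W(\zeta)=\Gamma(\zeta)u_\zeta$, Lemma \ref{L:mult} gives holomorphy and the first two claims in \eqref{e:W}. For the third, write
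$$\zeta W(\zeta)-u=\big(\zeta\Gamma(\zeta)-\phi(\zeta)\big)u_\zeta+Au_\zeta .$$
By Lemma \ref{L:mult} and \eqref{e:Hs}, the norm of this function is at most $C(|\zeta|^{s/2}\mu^s+\mu^{2s})|\zeta|^{-s}$. \qed

\medskip
For $\sigma\ge\sqrt{a_0}\,\mu$, let $\gamma_\sigma$ be the path $\sigma^2e^{i\theta}$, $-\pi\le\theta\le\pi$, and define
$$v_\sigma:=\frac1{2\pi i}\int_{\gamma_\sigma}W(\zeta)\,d\zeta .$$
We have $-\Delta W=\zeta W-u$ in $D$, and entire functions have integral zero over $\gamma_\sigma$. By induction,
\begin{equation}\label{e:vk}
(-\Delta)^kv_\sigma=\frac1{2\pi i}\int_{\gamma_\sigma}\zeta^kW(\zeta)\,d\zeta\quad\mbox{in }D,\qquad k\ge0 .
\end{equation}
Note also that $v_\sigma$ is the average of $\zeta W(\zeta)$ over $\gamma_\sigma$. So by \eqref{e:W} there is $C_0\ge1$, independent of $\sigma$ and $k$, such that
\begin{equation}\label{e:v}
\|\Delta^kv_\sigma\|\le C_0\sigma^{2k}\quad(k\ge0),\qquad\|v_\sigma-u\|\le C_0(\mu/\sigma)^s .
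\end{equation}
Here and below, powers of $\Delta$ are taken in the sense of distributions in $D$.

\section{Propagation of smallness}

We show in turn that smallness passes from $u$ on $\omega$ to $u$ on compact subsets of $D$, then to $v_\sigma$ on compact subsets, and finally to $v_\sigma$ outside a layer of width $\ee/\sigma$. We keep the notation \eqref{e:norm}.

\begin{lem}\label{L:decay}
For each $\rho>0$ there are $c,C>0$ with the following property. If ${\rm Re}\,\zeta\le0$, $|\zeta|\ge1$, and $f,g\in L^2(D)$ satisfy $(\Delta+\zeta)f=g$ in $D$, then
$$\|f\|_{D_{2\rho}}\le\|g\|_{D_\rho}+Ce^{-c|\zeta|^{1/2}}\|f\| .$$
\end{lem}

\pf Take $\chi\in C_c^\infty(D_\rho)$ with $0\le\chi\le1$ and $\chi=1$ on $D_{3\rho/2}$. Then, on $\R^d$,
$$(\Delta+\zeta)(\chi f)=\chi g+2\,{\rm div}(f\nabla\chi)-f\Delta\chi .$$
The inverse of $\Delta+\zeta$ on $L^2(\R^d)$ has norm at most $1$. It is the convolution with
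$$-(2\pi)^{-d/2}(\kappa/|x|)^{d/2-1}K_{d/2-1}(\kappa|x|),\qquad\kappa=\sqrt{-\zeta},$$
where $K_\nu$ is the Macdonald function. Since $|\arg\kappa|\le\pi/4$, this kernel and its gradient are bounded by $Ce^{-c|\zeta|^{1/2}}$ for $|x|\ge\rho/2$. The support of $\nabla\chi$ is at distance at least $\rho/2$ from $D_{2\rho}$, and the lemma follows. \qed

\medskip
We shall use the following result of Vessella \cite{V}; see also \cite[Theorem 4]{AEWZ}. It is stated there for a ball, and the form below follows by a finite chain of balls.

\begin{thm}\label{T:V}
Let $O\subset\R^n$ be a domain and let $f$ be real analytic in $O$. Suppose that on each compact set $F\subset O$ we have $|\partial^\nu f|\le M\,C_F^{|\nu|+1}|\nu|!$ for all multi-indices $\nu$. Then for every compact $K\subset O$ and every $G\subset O$ of positive measure,
$$\sup_K|f|\le CM^{1-\theta}\|f\|_{L^1(G)}^\theta ,$$
where $C$ and $\theta\in(0,1)$ depend only on $O$, $K$, $G$ and the constants $C_F$.
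\end{thm}

\begin{prp}\label{P:int}
Suppose that $D$ is a bounded domain and that $\omega\subset D$ has positive measure. For each $\rho>0$ there are $C$ and $\theta\in(0,1)$ such that
$$\|u\|_{D_\rho}\le Ce^{C\mu}\|u\|_{L^1(\omega)}^\theta .$$
\end{prp}

\pf Let $\sigma=\sqrt{a_0}\,\mu$. For $t\ge\sigma^2$, put
$$J(t):=\frac1{2\pi i}\big(W(te^{-i\pi})-W(te^{i\pi})\big).$$
By \eqref{e:W}, $\Delta J(t)=tJ(t)$ in $D$ and $\|J(t)\|\le C$. So Lemma \ref{L:decay} gives $\|J(t)\|_{D_r}\le C_re^{-c_r\sqrt t}$ for every $r>0$. Cauchy's theorem in a slit annulus gives
$$v_\tau-v_\sigma=\int_{\sigma^2}^{\tau^2}J(t)\,dt,\qquad\tau>\sigma .$$
Let $\tau\to\infty$ and use \eqref{e:v}. We obtain $u=v_\sigma+\int_{\sigma^2}^\infty J(t)\,dt$ in $L^2_{loc}(D)$.

For $y\in\R$, define
$$\widetilde u(\cdot,y):=\frac1{2\pi i}\int_{\gamma_\sigma}\cosh(y\sqrt\zeta)\,W(\zeta)\,d\zeta+\int_{\sigma^2}^\infty\cos(y\sqrt t)\,J(t)\,dt .$$
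This is continuous in $y$ with values in $L^2_{loc}(D)$, and $\widetilde u(\cdot,0)=u$. The operator $\Delta+\partial_y^2$ annihilates the second term. It maps the first term to $u\cdot\frac1{2\pi i}\int_{\gamma_\sigma}\cosh(y\sqrt\zeta)\,d\zeta$, which is zero because the integrand is entire. So $\widetilde u$ is harmonic in $D\times\R$, by Weyl's lemma.

The $L^2$ norm of $\widetilde u$ on $D_r\times(-1,1)$ is at most $C_re^\sigma$. By the interior derivative estimates for harmonic functions, $u$ satisfies the hypothesis of Theorem \ref{T:V} with $O=D$ and $M=e^\sigma$. That theorem gives the result. \qed

\medskip
The second bound in \eqref{e:v} is far too weak to transfer exponential smallness from $u$ to $v_\sigma$. The next proposition does this by using the continuation of $W$ across the negative axis. The argument is a quantitative form of the one behind Watson's uniqueness theorem for asymptotic series (see \cite[Chapter VIII]{H}).

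\begin{prp}\label{P:Wat}
For all $\rho>0$ and $M\ge1$ there is $N\ge1$ with the following property. If $\sigma^2\ge8a_0\mu^2$ and $\|u\|_{D_\rho}\le e^{-N^3\sigma}$, then
$$\|\Delta^kv_\sigma\|_{D_{2\rho}}\le\sigma^{2k}e^{-M\sigma}\qquad\mbox{for all }k\ge0 .$$
\end{prp}

\pf In this proof $c$ and $C$ do not depend on $N$ or $\sigma$. The map $z\mapsto\zeta=\sigma^2z^3/8$ sends $\Pi:=\{|z|\ge1,\ {\rm Re}\,z\ge0\}$ into $\Omega$. By Proposition \ref{P:W}, the function
$$F(z):=\log\|W(\zeta)\|_{D_{2\rho}}$$
is subharmonic near $\Pi$, and $F\le C$ on $\Pi$.

Let $I:=\{iy:y\in\R,\ |y|\ge N^2\}$. If $z\in I$, then ${\rm Re}\,\zeta=0$ and $|\zeta|^{1/2}\ge N^3\sigma/\sqrt8$. So \eqref{e:W}, Lemma \ref{L:decay} and the hypothesis give
$$F\le C-cN^3\sigma\quad\mbox{on }I .$$

The path $\gamma_\sigma$ corresponds to the arc $\{|z|=2,\ |\arg z|\le\pi/3\}$. The map $z\mapsto z-1/z$ sends the interior of $\Pi$ conformally onto the right half-plane. It sends the arc to a fixed compact subset of the open half-plane, and $I$ onto $\{iy:|y|\ge N^2+N^{-2}\}$. Hence the harmonic measure of $I$ in $\Pi$ is at least $cN^{-2}$ at every point of the arc.

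By the two-constants theorem, $F\le C-cN\sigma$ on the arc. Now \eqref{e:vk} gives
$$\|\Delta^kv_\sigma\|_{D_{2\rho}}\le C\sigma^{2k+2}e^{-cN\sigma}.$$
Since $\sigma\ge1$, the claim follows when $N$ is large. \qed

\medskip
For the rest of this section $D$ is a bounded $C^{1,1}$ domain. Then there is $R\in(0,1]$ such that for every $z\in\partial D$, with inner unit normal $n$,
\begin{equation}\label{e:ball}
B(z+4Rn,4R)\subset D\quad\mbox{and}\quad B(z-4Rn,4R)\subset D^c .
\end{equation}
Let $\Sp$ be the unit sphere of $\R^d$ with its surface measure, and put $p:=(d-1)/2$. When $d=1$, we use counting measure on $\Sp=\{\pm1\}$ and read $t_+^0$ as $1_{\{t>0\}}$. Define
$$w_h(x):=\big|\{\theta\in\Sp:\ x+R\theta\in D_{R+h}\}\big| .$$

\begin{lem}\label{L:geo}
There is $C=C(D)$ such that for all $h\in(0,R]$ and $x\in\R^d$,
$$C^{-1}(\delta(x)-h)_+^p\le w_h(x)\le C(\delta(x)-h)_+^p .$$
\end{lem}

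\pf Write $\delta=\delta(x)$. If $\delta\le h$, no $\theta$ is counted. If $\delta>3R$, every $\theta$ is counted. In both cases the claim is clear.

Let $h<\delta\le3R$, and write $x=z+\delta n$ with $z\in\partial D$. For $y=x+R\theta$ and $\kappa=1-\theta\cdot n$, we have
\begin{align*}
|y-(z+4Rn)|^2&=(3R-\delta)^2+2R(4R-\delta)\kappa,\\
|y-(z-4Rn)|^2&=(5R+\delta)^2-2R(4R+\delta)\kappa .
\end{align*}
If $\kappa<(\delta-h)/(4R)$, the first distance is less than $3R-h$, so $y\in D_{R+h}$ by \eqref{e:ball}. Conversely, if $y\in D_{R+h}$, the second distance exceeds $5R+h$, which forces $\kappa<2(\delta-h)/R$. For $0<t\le6$, the cap $\{\kappa<t\}$ has measure comparable to $t^p$. \qed

\medskip
The following proposition concerns only the Laplacian. No boundary condition is imposed on $v$.

\begin{prp}\label{P:bd}
For every $\ee\in(0,1)$ there is $M=M(D,\ee)\ge1$ with the following property. If $\sigma\ge1/R$ and $v\in L^2(D)$ satisfies
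$$\|\Delta^kv\|\le\sigma^{2k}\quad\mbox{and}\quad\|\Delta^kv\|_{D_{R/4}}\le\sigma^{2k}e^{-M\sigma}\qquad\mbox{for all }k\ge0,$$
then $\|v\|_{D_{\ee/\sigma}}\le\ee$.
\end{prp}

\pf In this proof the constants $C$ and $C_1$ depend only on $D$. Consider the $\ell^2$-valued function $U:=\big((2\sigma^2)^{-k}\Delta^kv\big)_{k\ge0}$. It satisfies
\begin{equation}\label{e:U}
\int_D|U|^2\le\frac43,\qquad\int_{D_{R/4}}|U|^2\le\frac43e^{-2M\sigma},\qquad\Delta U=2\sigma^2\mathsf BU,
\end{equation}
where $\mathsf B$ is the left shift on $\ell^2$. Every $\Delta^jU$ belongs to $L^2(D;\ell^2)$, so $U$ is smooth in $D$ by interior regularity. Since $|\Delta U|\le2\sigma^2|U|$, integration by parts gives
\begin{equation}\label{e:Cac}
\int\chi^2|\nabla U|^2\le4\int(\sigma^2\chi^2+|\nabla\chi|^2)|U|^2
\end{equation}
for every real Lipschitz function $\chi$ with compact support in $D$.

Put $h:=\ee/(2\sigma)$ and $L:=N/h$, where $N\ge1$ will be chosen below. Note that $h\le R$ and $L\ge1/h\ge\sigma\ge1$.

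\smallskip
\emph{Step 1: an estimate on one sphere.} Let $P$ be the orthogonal projection of $L^2(\Sp;\ell^2)$ onto the spherical harmonics of degree at most $L$. (When $d=1$, $P$ is the identity and $\Delta_\Sp=0$.) Fix $y\in D_{R+h}$ and put $G(r):=P[U(y+r\,\cdot)]$ for $R/4\le r\le R$. In polar coordinates, \eqref{e:U} gives
$$G''+\frac{d-1}rG'+\frac1{r^2}\Delta_\Sp G=2\sigma^2\mathsf BG .$$
On the range of $P$, the operator $\Delta_\Sp$ has norm at most $CL^2$. Hence $\Phi:=L^2\|G\|_\Sp^2+\|G'\|_\Sp^2$ satisfies $|\Phi'|\le CL\Phi$, and $\Phi(R)\le e^{CL}\Phi(r)$. Averaging over $r\in[R/4,R/2]$ and using \eqref{e:Cac}, we get
$$\|G(R)\|_\Sp^2\le Ce^{CL}\int_{B(y,R/2)}(|U|^2+|\nabla U|^2)\le Ce^{CL}\int_{B(y,3R/4)}|U|^2 .$$
The last ball lies in $D_{R/4}$, so the right side is at most $Ce^{CL-2M\sigma}$. On the orthogonal complement of the range of $P$ we have $-\Delta_\Sp\ge L^2$. Therefore
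\begin{equation}\label{e:sph}
\int_\Sp|U(y+R\theta)|^2\,d\theta\le\frac{R^2}{L^2}\int_\Sp|\nabla U(y+R\theta)|^2\,d\theta+Ce^{CL-2M\sigma}.
\end{equation}

\emph{Step 2: integration over the centres.} Integrate \eqref{e:sph} over $y\in D_{R+h}$. By Fubini's theorem and Lemma \ref{L:geo},
$$I:=\int_D(\delta-h)_+^p|U|^2\le\frac C{L^2}\int_{D_h}\delta^p|\nabla U|^2+Ce^{CL-2M\sigma}.$$
Apply \eqref{e:Cac} with $\chi=\delta^{p/2}\big(1\wedge(2\delta/h-1)_+\big)$. This function equals $\delta^{p/2}$ on $D_h$, and $|\nabla\chi|\le Ch^{-1}\delta^{p/2}$. We obtain
$$\int_{D_h}\delta^p|\nabla U|^2\le\frac C{h^2}\int_D\delta^p|U|^2\le\frac C{h^2}(I+h^p),$$
where we used $\delta^p\le2^p((\delta-h)_+^p+h^p)$ and \eqref{e:U}. Since $Lh=N$, it follows that
$$I\le C_1N^{-2}(I+h^p)+C_1e^{C_1L-2M\sigma}.$$
Choose $N$ with $C_1N^{-2}\le\ee^2/4$. As $I$ is finite, it can be absorbed into the left side. Hence
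$$\|v\|^2_{D_{2h}}\le h^{-p}I\le\frac{\ee^2}2+2C_1\Big(\frac{2\sigma}\ee\Big)^p\exp\Big(\Big(\frac{2C_1N}\ee-2M\Big)\sigma\Big).$$
If $M$ is large enough, the last term is at most $\ee^2/2$ for all $\sigma\ge1$. \qed

\section{Upper and lower bounds}

\subsection{Upper bounds in $C^{1,1}$ domains}

{\bf Proof of Theorem \ref{T1}(i).} Let $u$ and $\mu$ be as in \eqref{e:norm}. We first bound the mass of $u$ near the boundary. If $x\in D$ and $\delta(x)\le h\le R$, then $|B(x,2h)\setminus D|\ge ch^d$ by \eqref{e:ball}. Since $u$ vanishes outside $D$,
$$|u(x)|^2\le Ch^{-d}\int_{|z|<2h}|u(x+z)-u(x)|^2\,dz .$$
By Plancherel's theorem, $\|u(\cdot+z)-u\|_{\R^d}\le2|z|^s\|u\|_{H^s}$. Integrating in $x$ and using \eqref{e:Hs}, we get
\begin{equation}\label{e:layer}
\|u\|_{D\setminus D_h}\le C_2(h\mu)^s,\qquad0<h\le R .
\end{equation}

We now fix the parameters in order. Choose $a\ge\sqrt{8a_0}\vee R^{-1}$ with $C_0a^{-s}\le1/4$, and put $\sigma=a\mu$. Choose $\ee\in(0,1)$ with $C_0\ee\le1/4$ and $C_2\ee^s\le1/4$. Let $M$ be given by Proposition \ref{P:bd}, and let $N$ be given by Proposition \ref{P:Wat} for this $M$ and $\rho=R/8$. None of $a$, $\ee$, $M$, $N$ depends on $\lambda$ or $u$.

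Suppose that $\|u\|_{D_{R/8}}\le e^{-N^3\sigma}$. By \eqref{e:v} and Proposition \ref{P:Wat}, the function $v_\sigma/C_0$ satisfies the hypotheses of Proposition \ref{P:bd}. So $\|v_\sigma\|_{D_{\ee/\sigma}}\le1/4$. Together with \eqref{e:layer} and \eqref{e:v}, this gives
$$1=\|u\|\le\|u\|_{D\setminus D_{\ee/\sigma}}+\|u-v_\sigma\|+\|v_\sigma\|_{D_{\ee/\sigma}}\le\frac34,$$
a contradiction. Hence, by Proposition \ref{P:int},
$$e^{-N^3a\mu}<\|u\|_{D_{R/8}}\le Ce^{C\mu}\|u\|_{L^1(\omega)}^\theta .$$
This proves \eqref{e:main}. \qed

\medskip
The next lemma is Miller's form \cite{M2} of the Lebeau--Robbiano argument. We include the short proof.

\begin{lem}\label{L:LR}
Let $D$ be a bounded open set and let $s>1/2$. Suppose that for all $\lambda\ge1$, $\tau\in(0,1]$ and $u\in E_\lambda$,
\begin{equation}\label{e:low}
\|e^{-\tau A}u\|^2\le C\tau^{-3}e^{C\lambda^{1/(2s)}}\int_0^\tau\|e^{-tA}u\|_\omega^2\,dt .
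\end{equation}
Then \eqref{e:cost} holds.
\end{lem}

\pf Let $\beta=1/(2s-1)$, $\tau\in(0,1]$ and $\lambda=N\tau^{-1-\beta}$ with $N\ge1$. Then $\lambda^{1/(2s)}=N^{1/(2s)}\tau^{-\beta}$. Given $f\in L^2(D)$, let $f_1$ be its projection onto $E_\lambda$. For $t\ge\tau/2$ we have $\|e^{-tA}(f-f_1)\|^2\le e^{-\tau\lambda}\|f\|^2$. Apply \eqref{e:low} to $e^{-\tau A/2}f_1$, with $\tau/2$ in place of $\tau$. We obtain, with $C_3$ independent of $N$ and $\tau$,
$$\|e^{-\tau A}f\|^2\le e^{C_3N^{1/(2s)}\tau^{-\beta}}\Big(\int_0^\tau\|e^{-tA}f\|_\omega^2\,dt+e^{-N\tau^{-\beta}}\|f\|^2\Big).$$
Since $2s>1$, we can fix $N$ with $N\ge2^\beta C_3N^{1/(2s)}$. Put $\Psi(\tau):=\exp(-C_3N^{1/(2s)}\tau^{-\beta})$. Then
$$\Psi(\tau)\|e^{-\tau A}f\|^2-\Psi(\tau/2)\|f\|^2\le\int_0^\tau\|e^{-tA}f\|_\omega^2\,dt .$$
Let $T\le1$. Use this with $\tau=2^{-j}T$ and with $e^{-\tau A}f$ in place of $f$, and sum over $j\ge1$. The left sides telescope, and we get $\mathcal C(T)^2\le1/\Psi(T/2)$. Since $\mathcal C$ is non-increasing, \eqref{e:cost} holds for all $T>0$. \qed

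\medskip\noindent
{\bf Proof of Corollary \ref{C1}(i).} For $u\in E_\lambda$ and $t\le\tau$, we have $e^{-tA}u\in E_\lambda$ and $\|e^{-\tau A}u\|\le\|e^{-tA}u\|$. So \eqref{e:main} implies \eqref{e:low}, and Lemma \ref{L:LR} applies. \qed

\subsection{Lower bounds}

We test the inequalities on Gaussian wave packets, as Koenig \cite{Ko} did for fractional heat equations without a boundary.

\medskip\noindent
{\bf Proof of Theorem \ref{T1}(ii) and Corollary \ref{C1}(ii).} We may assume that $B(0,2r)\subset D\setminus\omega$ with $r\le1$. Put $\kappa=r^2/4$. For $h\in(0,1]$, let
$$f(x):=\exp\Big(\frac{ix_1}h-\frac{|x|^2}{4h}\Big).$$
A Gaussian integration shows that for all $\tau\ge0$ and $|x|\ge r$,
$$|e^{\tau\Delta}f(x)|=\Big(\frac h{h+\tau}\Big)^{d/2}\exp\Big(-\frac1h\cdot\frac{h|x|^2/4+\tau}{h+\tau}\Big)\le e^{-\kappa/h}.$$
Take $\chi\in C_c^\infty(B(0,2r))$ with $0\le\chi\le1$ and $\chi=1$ on $B(0,r)$, and put $g=\chi f$. Then $|g-f|\le e^{-\kappa/h}$ on $\R^d$. Let $P_t$ be the semigroup of $Y$. By subordination, $|P_tg|\le2e^{-\kappa/h}$ outside $B(0,r)$ for all $t\ge0$. If $\tau_D$ is the exit time of $Y$ from $D$, the strong Markov property gives
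$$e^{-tA}g(x)=P_tg(x)-\E_x\big[P_{t-\tau_D}g(Y_{\tau_D});\ \tau_D\le t\big].$$
Hence
\begin{equation}\label{e:small}
|e^{-tA}g|\le4e^{-\kappa/h}\quad\mbox{on }\omega,\qquad t\ge0 .
\end{equation}

The norm $\|g\|$ is comparable to $h^{d/4}$, and $\|g\|_{H^1}\le Ch^{-1}\|g\|$. By interpolation, $\mathcal E(g,g)\le C_4h^{-2s}\|g\|^2$. Jensen's inequality for the spectral measure of $g$ now gives
\begin{equation}\label{e:big}
\|e^{-TA}g\|\ge e^{-C_4Th^{-2s}}\|g\|\ge ch^{d/4}e^{-\kappa/(2h)}\qquad\mbox{for }T\le T_h:=\frac{\kappa h^{2s-1}}{2C_4}.
\end{equation}
By \eqref{e:small} and \eqref{e:big},
$$\mathcal C(T)\ge cT^{-1/2}h^{d/4}e^{\kappa/(2h)}\qquad\mbox{whenever }T\le T_h .$$
If $s>1/2$ and $T$ is small, choose $h$ with $T_h=T$. If $s\le1/2$, let $h\to0$; here $T_h$ is constant for $s=1/2$ and tends to infinity for $s<1/2$. This proves Corollary \ref{C1}(ii).

Now let $s\in(0,1]$ be arbitrary and let $\lambda$ be large. Define $h$ by $\lambda=2C_4h^{-2s}$, so that $\lambda T_h=\kappa/h$. Let $u$ be the projection of $e^{-T_hA}g$ onto $E_\lambda$. Then $\|u-e^{-T_hA}g\|\le e^{-\kappa/h}\|g\|$. By \eqref{e:small} and \eqref{e:big},
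$$\|u\|_\omega\le Ce^{-\kappa/h}\quad\mbox{and}\quad\|u\|\ge ch^{d/4}e^{-\kappa/(2h)} .$$
Since $1/h$ is a constant multiple of $\lambda^{1/(2s)}$, Theorem \ref{T1}(ii) follows. \qed

\subsection{Upper bounds in arbitrary open sets}

Here we use the fact that a non-zero function and its fractional Laplacian cannot both vanish in a ball. Its proof by inversion goes back to M. Riesz \cite{Ri}; see also \cite{GSU}, and \cite{RS} for quantitative versions. The function $V$ below is, up to a factor $cy^{2\alpha}$, the extension of \cite{CS}.

\begin{lem}\label{L:Cauchy}
Let $\phi$, $D$ and $\omega$ be as in Theorem \ref{T2}. Then for all $u\in E_\lambda$,
$$\|u\|\le Ce^{C\mu}\big(\|u\|_\omega+\|Au\|_\omega\big).$$
\end{lem}

\pf In both cases $\phi(\eta)=b\eta+\eta^\alpha$ with $b\in\{0,1\}$ and $\alpha\in(0,1)$. Write $B_r=B(0,r)$. We may assume that $B_{4r}\subset\omega\subset D\subset B_{R_1}$, that $\|u\|=1$, and that $\ee:=\|u\|_\omega+\|Au\|_\omega\le1/4$. The exponent $\theta\in(0,1)$ below may decrease from line to line, and does not depend on $\lambda$ or $u$.

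Take $\chi\in C_c^\infty(B_{4r})$ with $0\le\chi\le1$ and $\chi=1$ on $B_{3r}$. Put $f=(1-\chi)u$, $q=d+2\alpha$, and
$$V(x,y):=\int f(z)\,(|x-z|^2+y^2)^{-q/2}\,dz .$$
In $B_{3r}$, the function $V_0:=V(\cdot,0)$ is a constant multiple of
$$(-\Delta)^\alpha f=Au+b\Delta(\chi u)-(-\Delta)^\alpha(\chi u).$$
So $V_0$ agrees there with a distribution whose $H^{-2}(\R^d)$ norm is at most $C\ee$. Also, $V_0$ extends holomorphically to a fixed complex neighbourhood of $\overline{B_{2r}}$, where $|V_0|\le C$. After a cut-off, interpolation between $H^{-2}$ and $H^2$ gives $\|V_0\|_{B_r}\le C\ee^{1/2}$. By Theorem \ref{T:V}, $|V_0|\le C\ee^\theta$ on $B_r$. The two-constants theorem on complex lines gives a bound of the same form in a fixed complex neighbourhood of $\overline{B_{r/2}}$. By Cauchy's estimates,
$$|\Delta^kV_0|\le C^{k+1}(2k)!\,\ee^\theta\quad\mbox{on }B_{r/2},\qquad k\ge0 .$$
The binomial series and the identity $\Delta|x|^{-q-2j}=4(q/2+j)(\alpha+1+j)|x|^{-q-2j-2}$ give
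$$V(x,y)=\sum_{k=0}^\infty\frac{(-1)^ky^{2k}\Delta^kV_0(x)}{4^k\,k!\,(\alpha+1)\cdots(\alpha+k)},\qquad|x|<r/2,\ |y|<r .$$
Therefore $|V|\le C\ee^\theta$ in a fixed neighbourhood of the origin of $\R^{d+1}$.

For $Z\in\R^{d+1}\setminus\{0\}$, let $Z^*=Z/|Z|^2$, and identify $z\in\R^d$ with $(z,0)$. Then
$$V^*(Z):=|Z|^{-q}V(Z^*)=\int f(z)|z|^{-q}|Z-z^*|^{-q}\,dz .$$
The right side satisfies the hypothesis of Theorem \ref{T:V}, with $M=1$, in the domain
$$O=\R^{d+1}\setminus\{(z,0):1/R_1\le|z|\le1/(3r)\}.$$
It is bounded by $C\ee^\theta$ on a fixed ball in $O$. The image of the hyperplane $\{y=1\}$ under the inversion has compact closure in $O$. So Theorem \ref{T:V} gives
$$|V(x,1)|\le C\ee^\theta(1+|x|)^{-q},\qquad x\in\R^d .$$

The Fourier transform of $V(\cdot,1)$ is $c|\xi|^\alpha K_\alpha(|\xi|)\widehat f(\xi)$, and $|\xi|^\alpha K_\alpha(|\xi|)\ge ce^{-2|\xi|}$. By \eqref{e:Hs}, there is a constant $N$ with $\|\widehat u\|_{\{|\xi|>N\mu\}}\le1/4$. Since $\|u-f\|\le1/4$, we conclude that
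$$\frac12\le\|\widehat f\|_{\{|\xi|\le N\mu\}}\le Ce^{2N\mu}\ee^\theta .$$
This proves the lemma. \qed

\medskip\noindent
{\bf Proof of Theorem \ref{T2}.} Let $u\in E_\lambda$ and $\tau\in(0,1]$. Put $g(t)=(e^{-tA}u)|_\omega$ and $I^2=\int_0^\tau\|e^{-tA}u\|^2\,dt$. Write $\|\cdot\|_*$ for the norm of $L^2((0,\tau)\times\omega)$. We have $g'=-(Ae^{-tA}u)|_\omega$, and $\|g''\|_*\le\mu^4I$ by \eqref{e:Hs}. We use the standard interpolation inequality
$$\|g'\|_*\le C\big(\kappa^{-1}\|g\|_*+\kappa\|g''\|_*\big),\qquad0<\kappa\le\tau .$$
Together with Lemma \ref{L:Cauchy}, it gives a constant $C_5\ge1$ such that
$$I\le C_5e^{C_5\mu}\big(\kappa^{-1}\|g\|_*+\kappa\mu^4I\big).$$
Taking $\kappa=\tau/(2C_5\mu^4e^{C_5\mu})$, we get $I\le C\tau^{-1}e^{C\mu}\|g\|_*$. Since $\tau\|e^{-\tau A}u\|^2\le I^2$, this implies \eqref{e:low}. Lemma \ref{L:LR} now gives \eqref{e:cost}. \qed

\end{document}
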